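# Order-one fluctuations and the Gumbel law for the Ising p-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Ising pure $p$-spin model with fixed $p\ge3$, we prove that the extensive free energy has bounded fluctuations at every temperature, including zero. For $p\ge4$ we find the limit law: the centred ground-state energy is asymptotically Gumbel, and the centred log-partition function is asymptotically the logarithm of a stable variable. The proof adapts the Gaussian conditioning method of Dembo and Subag to the hypercube.

## 1. Introduction

Fix an integer $p\ge3$ and a temperature $T\ge0$. Let $J$ be a standard Gaussian vector in $(\mathbb R^N)^{\otimes p}$. For $\sigma\in\{\pm1\}^N$ put
$$H(\sigma)=\langle J,v_\sigma\rangle,\qquad v_\sigma=N^{-(p-1)/2}\sigma^{\otimes p}.$$
Then $\mathbb EH(\sigma)H(\rho)=N\xi(R(\sigma,\rho))$, where $\xi(u)=u^p$ and $R(\sigma,\rho)=\sigma\cdot\rho/N$. We study
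$$F_N=T\log\sum_\sigma e^{H(\sigma)/T}\quad(T>0),\qquad F_N=\max_\sigma H(\sigma)\quad(T=0).$$

Let $\theta(u)=u\xi'(u)-\xi(u)$. For integrable $\gamma:[0,1)\to[0,\infty)$, let $\Phi_\gamma(u,x)$ solve
$$\partial_u\Phi+\tfrac12\xi''(u)\big(\Phi''+\gamma(u)\Phi'^2\big)=0,\qquad \Phi(1,x)=T\log(2\cosh(x/T)).$$
Primes on $\Phi$ are $x$-derivatives, and $\Phi(1,x)=|x|$ if $T=0$. Set
$$\mathcal P(\gamma)=\Phi_\gamma(0,0)-\tfrac12\int_0^1\gamma\,d\theta .$$
The Parisi formula says that $\mathbb EF_N/N\to f:=\min\mathcal P(\gamma)$, the minimum being over nondecreasing right-continuous $\gamma\le1/T$. Let $\gamma_*$ be the unique minimizer and put
$$m=\gamma_*(0).$$
For $T>0$, $mT$ is the mass of the Parisi measure at zero. The inequality $mT<1$ characterizes the low-temperature phase, $T=0$ included.

**Theorem.** *Let $p\ge3$ and $T\ge0$. Then $m>0$, and the following hold.*

**(a)** *There is $c>0$ with $\sup_N\mathbb E\exp(c|F_N-\mathbb EF_N|)<\infty$. If $mT<1$, then $\liminf_N\operatorname{Var}F_N>0$.*

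**(b)** *If $p\ge4$, then $F_N-\mathbb EF_N$ converges in law, with all moments, to $X-\mathbb EX$. For $T=0$, $\mathbb P(X\le x)=\exp(-e^{-mx})$. For $T>0$, $X=T\log Z$, where $\mathbb Ee^{-\lambda Z}=\exp(-\lambda^{mT})$. In particular,*
$$\operatorname{Var}F_N\longrightarrow\frac{\pi^2}{6}\Big(\frac1{m^2}-T^2\Big).$$

We do not identify the limit law for $p=3$, and we do not expand $\mathbb EF_N$ beyond leading order.

### Previous results

To our knowledge, the best variance bounds for these models at low temperature were $O(N/\log N)$ for $T>0$, going back to Chatterjee [Cha], and $o(N)$ for $T=0$ and even $p$, due to Chen, Handschy and Lerman [CHL]. Sharp fluctuation results were known at high temperature and for the random energy model, which is the formal limit $p=\infty$ (Bovier, Kurkova and Löwe [BKL]). Upper large deviations at speed $N$ were found in [T2, CGKLM].

For spherical spins, Subag and Zeitouni [SZ] proved the Gumbel law for the ground state, and Subag [S] proved tightness of the centred free energy at sufficiently low temperature. The Ising case $p=2$ is different: Aronow and Lopatto [AL] place its low-temperature variance between orders $N^{4/15}$ and $N^{7/15}$.

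Our theorem gives the exact order for every $p\ge3$ throughout the low-temperature phase, and the exact law for $p\ge4$. It includes the Gardner phase of full replica symmetry breaking (see [Z]).

### Method

Dembo and Subag [DS] study low-temperature spherical Gibbs measures by counting the centres of the relevant states. These centres have zero annealed complexity. A first-moment formula therefore turns questions about a random centre into questions about a fixed point under a conditioned Gaussian law.

We apply this idea to fluctuations, which [DS] does not consider. We replace critical points by *peaks*, which are maxima over macroscopic caps. Being a peak is a convex condition on the disorder, and this has two consequences. First, Hargé's inequality can replace the explicit conditional law used in [DS]. Second, the expected number of peaks is log-concave in their height, so exponential-scale estimates determine its shape at scale one.

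Log-concavity of a planted law is also used, differently, in [AL]. The resampling argument in Section 7 is inspired by [Li, RA, SZ].

Constants $c,C>0$ may depend on $p$ and $T$, and $N$ is always large.

## 2. Preliminaries

Besides Slepian's inequality and standard concentration bounds, we use three general facts.

**(G1)** Marginals of log-concave functions are log-concave (Prékopa).

**(G2)** Let $Q$ have a log-concave density with respect to the law of $J$, and let $\bar J=\mathbb E_QJ$. Then $\mathbb E_Q\varphi(J)\le\mathbb E\varphi(J+\bar J)$ for convex $\varphi$ (Hargé [H]). Also, $Q(|\varphi-\mathbb E_Q\varphi|>t)\le2e^{-t^2/2}$ for $1$-Lipschitz $\varphi$ [Le].

**(G3)** If $(Z_t)$ is centred, $(g_t)$ is centred Gaussian, and $\|Z_t-Z_s\|_{\psi_2}\le K\|g_t-g_s\|_2$, then $\mathbb E\max Z_t\le CK\,\mathbb E\max g_t$ (Talagrand; see [V, §8.6]).

We also use the following facts about the Parisi formula. Those taken from [CHL] concern only the variational problem on $[0,1]$, where the parity of $p$ plays no role.

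**(P1)** If $h\sum_i\sigma_i$ is added to $H$, then $\mathbb EF_N/N$ tends to $f(h)=\min_\gamma\{\Phi_\gamma(0,h)-\frac12\int\gamma\,d\theta\}$. The minimizer is unique, and $\gamma\mapsto\Phi_\gamma$ is Lipschitz from $L^1$ to $L^\infty$ [T1, P, AC2, AC3, CHL].

**(P2)** The function $\Phi=\Phi_{\gamma_*}$ is even and convex in $x$, with bounded $x$-derivatives away from $u=1$. Let
$$dX_u=\gamma_*\xi''\Phi'(u,X_u)\,du+\sqrt{\xi''}\,dW_u,\qquad X_0=h,$$
and put $\Gamma_h(u)=\mathbb E_h\Phi'(u,X_u)^2$. Itô's formula gives
$$\Gamma_h'=\xi''\,\mathbb E_h\Phi''(u,X_u)^2,\qquad \frac d{du}\mathbb E_h\Phi''(u,X_u)=-\gamma_*\Gamma_h'.$$
The measure on $[0,1)$ with distribution function $\gamma_*$ is nonzero. Every $q$ in its support satisfies $\Gamma_0(q)=q$ and $\Gamma_0'(q)\le1$ [AC1, CHL].

**(P3)** For $\beta=1/T<\infty$, let $\mu$ be the Parisi measure, with distribution function $T\gamma_*$. The convex function $\beta\mapsto\beta f$ has derivative $\beta(1-\int u^p\,d\mu)$ [P, Ch. 3].

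**(P4)** For $0<s<1/T$, $\lim\frac1{sN}\log\mathbb Ee^{sF_N}=\inf\mathcal P(\gamma)$, the infimum being over nondecreasing $\gamma$ with $s\le\gamma\le1/T$ [CGKLM, Theorems 2.1 and 3.1]. In particular, the limit is $f$ when $s<m$.

**Lemma 1.**

(i) *$m>0$.*

(ii) *$f(h)\le f+\chi h^2/2$, where $\chi=\sqrt{2\log2}$.*

(iii) *For all $C_0,\delta>0$ there is $\kappa>0$ with the following property. If $\gamma\le1/T$ is nondecreasing and constant on $[0,1/3)$, with $\int\gamma\le C_0$ and $|\gamma(0)-m|\ge\delta$, then $\mathcal P(\gamma)\ge f+\kappa$.*

*Proof.* (i) Let $q$ be the least point of the support in (P2). If $q>0$, then $X_q$ is centred Gaussian with variance $\xi'(q)$. Since $\Phi'$ is odd, the Gaussian Poincaré inequality gives
$$q=\Gamma_0(q)\le\xi'(q)/\xi''(q)=q/(p-1),$$
which is impossible. So $q=0$. Moreover, $\Gamma_0(u)\le Cu^{p-1}<u$ for small $u>0$. Hence $0$ is isolated in the support, and is an atom.

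(ii) By continuity in $T$, assume $T>0$. From (P2) and $\Phi''(1,\cdot)=\beta(1-\Phi'(1,\cdot)^2)$ we get
$$\Phi''(0,h)=\beta\Big(1-\int\Gamma_h\,d\mu\Big).$$
The drift of $X$ is odd, so $|X|$ is a continuous Markov process. By coupling, it is stochastically increasing in its starting point. As $\Phi'^2$ increases in $|x|$, we have $\Gamma_h\ge\Gamma_0$. Thus
$$\Phi''(0,h)\le\beta\Big(1-\int u\,d\mu\Big)\le\beta\Big(1-\int u^p\,d\mu\Big)\le\chi.$$
The last step uses (P3), convexity, and $\mathbb E\max H\le\chi N$. Now use $\gamma_*$ as a trial function in (P1).

(iii) Otherwise there are such $\gamma_n$ with $\mathcal P(\gamma_n)\to f$. By Helly's theorem, a subsequence converges a.e., and locally boundedly on $[0,1)$, to an integrable $\gamma_\infty\ne\gamma_*$. By uniqueness it suffices to show $\mathcal P(\gamma_\infty)\le f$. For $T>0$ this follows from $L^1$-continuity.

For $T=0$ and $v<1$, put $\gamma^v=\gamma1_{[0,v)}$ and $\varepsilon_v=(\xi'(1)-\xi'(v))^{1/2}$. Comparison with affine solutions gives
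$$\Phi_\gamma(v,x)\ge|x|+\tfrac12\int_v^1\gamma\xi'',$$
whereas $\Phi_{\gamma^v}(v,x)\le|x|+\varepsilon_v$. Since $\theta'\le\xi''$, comparison on $[0,v]$ yields $\mathcal P(\gamma^v)\le\mathcal P(\gamma)+\varepsilon_v$ for every $\gamma$. The $L^1$-Lipschitz bound does not require monotonicity. Hence $\mathcal P(\gamma_\infty^v)=\lim\mathcal P(\gamma_n^v)\le f+\varepsilon_v$. Let $v\uparrow1$. ∎

## 3. Conditioning on a peak

For odd $p$, let $\Sigma=\{\pm1\}^N$. For even $p$, let $\Sigma$ be the cube modulo $\sigma\sim-\sigma$, let $R$ denote the absolute overlap, and represent each class by a vector with nonnegative coordinate sum. Write $\mathbf 1=(1,\dots,1)$, $M(\rho)=R(\rho,\mathbf 1)$ and $\Sigma_u=\{M=u\}$.

To treat all temperatures together, take independent standard Gumbel variables $G$ and $(G_\sigma)_{\sigma\in\Sigma}$. Their density is log-concave. Put
$$Y(\sigma)=H(\sigma)+TG_\sigma,\qquad Y(B)=\max_{B}Y,\qquad L=Y(\Sigma).$$
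The law of $Y$ is invariant under coordinate permutations and sign changes, and ties have probability zero. For $T>0$ and given $H$, the variable $Y(B)$ has the law of $T\log\sum_Be^{H/T}+TG$. Hence, for all $T\ge0$,
$$L\overset d=F_N+TG-T\log(2^N/|\Sigma|).\tag{1}$$
Likewise, Gaussian concentration gives $\mathbb Ee^{\lambda Y(B)}\le2\exp(\lambda\mathbb EY(B)+\lambda^2N/2)$ for $0<\lambda\le1/(2T)$.

Define the deterministic potential
$$V(\rho)=N\min\{0.42\,M(\rho)^2,\ 2|M(\rho)|^3\}.$$
Lemma 1(ii) with $h=u/\chi$ gives $\mathbb EY(\Sigma_u)\le N(f-u^2/(2\chi))+o(N)$. This is uniform in $u$, because the normalized free energies are $1$-Lipschitz in $h$. Since $1/(2\chi)>0.424$, summing over $u$ gives, for fixed $\eta\ge0$ and $\lambda$ as above,
$$\mathbb E\exp\Big(\lambda\max_{|M|\ge\eta}(Y+V)\Big)\le\exp N\Big(\lambda(f-0.004\eta^2)+\frac{\lambda^2}2+o(1)\Big).\tag{2}$$

Set $r=0.35$ if $p=3$, and $r=0.55$ if $p\ge4$. Call $\sigma$ a **peak** if $Y(\sigma)\ge Y(\rho)$ whenever $R(\sigma,\rho)\ge r$. Let $\mathrm{In}=\{M\ge r\}$ and $\mathrm{Out}=\{M<r\}$. For $d\ge0$, define
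$$\mathcal C(x,d)=\{Y(\mathbf 1)\ge x,\ Y(\mathrm{In})\le Y(\mathbf 1)+d\},\qquad\Lambda(x)=|\Sigma|\,\mathbb P(\mathcal C(x,0)).$$
Thus $\Lambda(x)$ is the expected number of peaks of height at least $x$. The constraints are jointly convex in $(J,(G_\sigma),x)$, so $\Lambda$ is log-concave by (G1). Also,
$$\mathbb P(L\ge x)=\Lambda(x)\,\mathbb P\big(Y(\mathrm{Out})<Y(\mathbf 1)\mid\mathcal C(x,0)\big).\tag{3}$$

**Lemma 2 (conditioning).** *Let $\mathcal C=\mathcal C(x,d)$ satisfy $|\Sigma|\mathbb P(\mathcal C)\ge e^{-N/100}$. For nonempty $B\subset\mathrm{Out}$ and convex nondecreasing $\varphi\ge0$,*
$$\mathbb E[\varphi(Y(B))\mid\mathcal C]\le\mathbb E\,\varphi\big(\max_B(Y+V)+CN^{-1/2}\big).$$

*Proof.* The event $\mathcal C$ does not involve $(G_\rho)_{\rho\in\mathrm{Out}}$, and $\mathbb P(\mathcal C\mid J)$ is log-concave in $J$. By (G2), it suffices to show that $\bar J=\mathbb E[J\mid\mathcal C]$ satisfies $\langle\bar J,v_\rho\rangle\le V(\rho)+CN^{-1/2}$ on $\mathrm{Out}$.

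Suppose a vector $z$ has nonnegative inner product with $v_{\mathbf 1}$ and with every $v_{\mathbf 1}-v_\sigma$, $\sigma\in\mathrm{In}$. Then $\mathbb P(\mathcal C\mid J)$ is nondecreasing in direction $z$, so $\langle\bar J,z\rangle\ge0$. By Farkas' lemma,
$$\bar J=\pi_0v_{\mathbf 1}+\sum_{\sigma\in\mathrm{In}}\pi_\sigma(v_{\mathbf 1}-v_\sigma),\qquad\pi_0,\pi_\sigma\ge0.$$
Averaging over permutations, we may assume that $\pi_\sigma$ depends only on $M(\sigma)$. The bound $\mathbb E[H(\mathbf 1)\mid\mathcal C]\le(2N\log(1/\mathbb P(\mathcal C)))^{1/2}$ gives
$$\pi_0+\sum_\sigma\pi_\sigma(1-M(\sigma)^p)=\frac{\langle\bar J,v_{\mathbf 1}\rangle}N\le\sqrt{2(\log2+0.01)}<1.186.$$

Consider a tuple $(i_1,\dots,i_p)$ in which exactly $k$ indices occur an odd number of times. The corresponding entry of $\bar J$ is $N^{-(p-1)/2}j_k$, where
$$j_k=\pi_0+\sum_\sigma\pi_\sigma(1-\sigma_1\cdots\sigma_k).$$
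Since $0\le1-\sigma_1\cdots\sigma_k\le\sum_{i\le k}(1-\sigma_i)$, and $1-M\le1-M^p$ on $\mathrm{In}$, we have $0\le j_k\le2p$.

Inclusion–exclusion over the partitions $\Pi$ of $\{1,\dots,p\}$ now gives
$$\langle\bar J,v_\rho\rangle=\sum_\Pi c_\Pi N^{1-p+|\Pi|}M(\rho)^{k(\Pi)},\qquad|c_\Pi|\le C,$$
where $k(\Pi)$ counts the blocks of odd size. The partition into singletons contributes $j_pNM^p$. Every other partition has $k\le p-2$ and $|\Pi|\le(p+k)/2$, so its term is at most $CN|M|^kN^{-(p-k)/2}$ in absolute value. Taking $\rho=\mathbf 1$ shows $j_p\le1.19$. Young's inequality then gives
$$\langle\bar J,v_\rho\rangle\le1.19N(M^p)_++0.01N|M|^p+CN^{1-p/2}.$$
This implies the claim, because $1.2\,r^{p-2}\le0.42$ and $M<0$ occurs only for odd $p$. ∎

Combine Lemma 2 with (2), taking $\lambda$ small. For such $\mathcal C$ and fixed $\eta\ge0$, $\delta>0$, we obtain
$$\mathbb P\Big(Y(\mathrm{Out}\cap\{|M|\ge\eta\})\ge N(f-0.004\eta^2+\delta)\ \Big|\ \mathcal C\Big)\le e^{-c(\delta)N}.\tag{4}$$

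**Lemma 3 (approximate peaks).** *Let $\varepsilon=\varepsilon_N\to0$. Suppose that on an event $\mathcal E$,*
$$|H(\mathbf 1)|\le CN,\qquad Y(\mathbf 1)\ge x-\varepsilon N,\qquad Y(\{M\ge1/3\})\le Y(\mathbf 1)+\varepsilon N.$$
*Then $|\Sigma|\mathbb P(\mathcal E)\le e^{o(N)}\Lambda(x)$.*

*Proof.* Translate $J$ by $\sqrt\varepsilon\,v_{\mathbf 1}$. This adds $\sqrt\varepsilon NM^p$ to $Y$, and the translated event has probability at least $e^{-o(N)}\mathbb P(\mathcal E)$. On that event, the maximizer $\sigma$ of $Y$ over $\{M\ge1/3\}$ satisfies $Y(\sigma)\ge x$ and $M(\sigma)^p\ge1-\sqrt\varepsilon$. Since $r>1/3$, it is a peak. There are only $e^{o(N)}$ possible $\sigma$, so a union bound finishes the proof. ∎

## 4. The expected number of peaks

Let $U$ be the set of values of $M$ in $[1/3,1)$. For $u\in U$, define the Franz–Parisi free energy $\ell_u=T\log\sum_{\Sigma_u}e^{H/T}$, read as $\max_{\Sigma_u}H$ when $T=0$. The next lemma is a version of Guerra's interpolation [Gu] for joint negative moments.

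**Lemma 4.** *Let $s>0$ and $w_u\ge0$ for $u\in U$, with $b:=s+\sum_uw_u\le1/T$. Put $\gamma(v)=s+\sum_{u\le v}w_u$. Then*
$$\Xi(s,w):=\frac1N\log\Big(2^N\,\mathbb E\exp\Big[bH(\mathbf 1)-\sum_uw_u\ell_u\Big]\Big)\ge s\,\mathcal P(\gamma).$$

*Proof.* The case $T=0$ follows by letting $T\downarrow0$. For $T>0$, replace $H,\xi,s,w$ by $H/T,\xi/T^2,Ts,Tw$. We may thus take $T=1$, with $\xi$ a multiple of $u^p$. In this proof $R$ is the signed overlap.

List $\{0\}\cup U\cup\{1\}$ as $0=u_0<\dots<u_k=1$, and index $w$ and $\ell$ by $j$. Put $w_k=1-b$ and $\ell_k=H(\mathbf 1)$. By continuity, assume all $w_j>0$. Unlabelled sums run over $1\le j\le k$. Tilting by $e^{H(\mathbf 1)}$ adds $N\xi(u_j)$ to $\ell_j$, so
$$N\Xi=N\Big(\log2+\frac{\xi(1)}2-\sum w_j\xi(u_j)\Big)+\log\mathbb Ee^{-\sum w_j\ell_j}.\tag{5}$$

*The interpolation.* Let $B_0,\dots,B_N$ be independent Brownian motions. For each $j\ge1$, independently take a Ruelle cascade $(\nu_\alpha)$ with parameters $\gamma(u_j)<\dots<\gamma(u_{k-1})$; it is trivial for $j=k$. Write $q(\alpha,\alpha')\in\{u_j,\dots,u_k\}$ for its tree overlap. Attach independent centred Gaussian fields $y_\alpha$ and $z_{\alpha,i}$, $i\le N$, with covariances $\theta(q)-\theta(u_j)$ and $\xi'(q)-\xi'(u_j)$ respectively. Let $\mathbb E'$ average over the cascades and these fields only.

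For $\rho\in\Sigma_{u_j}$, define
$$H_t(\rho,\alpha)=\sqrt t\,\big[H(\rho)+\sqrt N\big(B_0(\theta(u_j))+y_\alpha\big)\big]+\sqrt{1-t}\sum_{i=1}^N\rho_i\big(B_i(\xi'(u_j))+z_{\alpha,i}\big),$$
and put
$$\ell_j(t)=\mathbb E'\log\sum_{\rho\in\Sigma_{u_j},\,\alpha}\nu_\alpha e^{H_t(\rho,\alpha)},\qquad\phi(t)=\mathbb Ee^{-\sum w_j\ell_j(t)}.$$
Let $\mathcal G_j$ be the Gibbs measure of this sum, and $\bar{\mathcal G}_j$ the $\mathbb E'$-average of its $\rho$-marginal. Put $\Delta(R,q)=\xi(R)-R\xi'(q)+\theta(q)$. In Gaussian integration by parts, the diagonal terms cancel because $\Delta(1,1)=0$. What remains is
$$\phi'(t)=\frac N2\,\mathbb E\,e^{-\sum w_j\ell_j(t)}\Big[\sum_{j,j'}w_jw_{j'}\big\langle\Delta(R,u_j\wedge u_{j'})\big\rangle_{\bar{\mathcal G}_j\otimes\bar{\mathcal G}_{j'}}+\sum w_j\,\mathbb E'\big\langle\Delta(R,q(\alpha,\alpha'))\big\rangle_{\mathcal G_j^{\otimes2}}\Big].$$
All configurations here have $M\ge1/3$, so $R\ge-1/3$. Every second argument of $\Delta$ is at least $1/3$. Now $\Delta(R,q)\ge0$ for $R\ge0$ by convexity, and $\Delta(R,q)\ge\theta(q)-\xi(q)\ge0$ for $-q\le R<0$. Hence $\phi(1)\ge\phi(0)$, for either parity of $p$.

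*The endpoint $t=1$.* The cascade recursion [P, Theorem 2.9] gives
$$\ell_j(1)=\ell_j+\sqrt NB_0(\theta(u_j))+\frac N2\int_{u_j}^1\gamma\,d\theta.$$
Therefore
$$\log\phi(1)=\log\mathbb Ee^{-\sum w_j\ell_j}+\frac N2\int_0^1\big[(1-\gamma)^2-\gamma(\gamma-s)\big]\,d\theta.\tag{6}$$

*The endpoint $t=0$.* Add the vanishing term $\xi'(u_j)(\sum_i\rho_i-Nu_j)$ to $H_0$, and extend the sum to the whole cube. The same recursion gives
$$\ell_j(0)\le-Nu_j\xi'(u_j)+\sum_{i=1}^N\Phi_\gamma\big(u_j,B_i(\xi'(u_j))+\xi'(u_j)\big).$$
Write $\Psi_j=\Phi_\gamma(u_j,B_1(\xi'(u_j)))$. Removing the unit drift of $B_1$ produces the density $e^{B_1(\xi'(1))-\xi'(1)/2}$. By evenness, we may replace this density by $\frac12e^{\Psi_k-\xi'(1)/2}$. Moreover,
$$\Psi_k-\sum w_j\Psi_j=s\Psi_0+\sum_{j=0}^{k-1}\gamma(u_j)(\Psi_{j+1}-\Psi_j).$$
By the Cole–Hopf formula, the exponential of the last sum has mean one. Thus
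$$\log\phi(0)\ge N\Big(\sum w_ju_j\xi'(u_j)-\log2-\frac{\xi'(1)}2+s\Phi_\gamma(0,0)\Big).\tag{7}$$

Combine (5)–(7), using $\sum w_j\theta(u_j)=\int(1-\gamma)\,d\theta$. This gives
$$\Xi\ge s\Phi_\gamma(0,0)+\int_0^1\Big[\tfrac12-\gamma-\tfrac12(1-\gamma)^2+\tfrac12\gamma(\gamma-s)\Big]d\theta=s\mathcal P(\gamma).\qquad∎$$

**Proposition 5.** *There are $a_N=Nf+o(N)$ such that*
$$\log\Lambda(a_N+x)=-(m+o(1))\,x\quad\text{uniformly for }|x|\le N^{2/3}.$$
*Consequently, by log-concavity and (3),*
$$\mathbb P(L\ge a_N+x)\le\Lambda(a_N+x)\le e^{-mx/2}\qquad(x\ge0).\tag{8}$$

*Proof.* The functions $S_N(t)=N^{-1}\log\Lambda(N(f+t))$ are concave, nonincreasing, and at most $\log2$. Let $S$ be any pointwise subsequential limit, allowing the value $-\infty$. It suffices to prove
$$S(t)=-mt+o(|t|)\qquad(t\to0).\tag{9}$$
Indeed, we then define $a_N$ by $\Lambda(a_N)=1$. Concavity gives $S_N'(t_N\pm)\to-m$ whenever $t_N\to0$.

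*Step 1: upper bound.* By (3), $S(t)\ge0$ for $t<0$. Suppose $0<mt<1/100$ and $S(t)>-mt$. Then (3) and (4) give $\mathbb P(L\ge N(f+t))\ge\frac12e^{NS_N(t)}$. This contradicts (1), (P4) and Markov's inequality. So $S(t)\le-mt$ for small $t>0$, and concavity extends this to
$$S(t)\le-mt\qquad\text{for all }t>0.\tag{10}$$
In view of (10) and concavity, (9) follows once we show $S(t)\ge-mt-o(|t|)$ for $t$ of either sign.

*Step 2: an optimal tilt.* Fix a small $t$ and put $x=f+t>0$. Let $K=1/T$ if $T>0$, and $K=\log N$ if $T=0$. In both cases $K\ge m$. Choose $(s,w)$ minimizing $\Xi(s,w)-sx$ subject to
$$s\ge m/2,\qquad w\ge0,\qquad b\le K.$$
Let $Q$ be the law of $J$ tilted by $\exp[bH(\mathbf 1)-\sum_uw_u\ell_u]$, and put $E=\mathbb E_QH(\mathbf 1)/N$. The Karush–Kuhn–Tucker conditions give a multiplier $\lambda\ge0$, which vanishes unless $b=K$. With $x'=E+\lambda$, they state that

- $\mathbb E_Q\ell_u\le Nx'$ for all $u$, with equality if $w_u>0$;
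- $x'\ge x$, with equality if $s>m/2$.

Let $\mathcal E_0$ be the event that $H(\mathbf 1)$ and all $\ell_u$ lie within $N^{2/3}$ of their $Q$-means. These functions are $\sqrt N$-Lipschitz and the tilt is log-concave, so $Q(\mathcal E_0)\ge1/2$ by (G2). On $\mathcal E_0$, the exponent of the tilt equals $N(sx'-K\lambda)+o(N)$. By Lemma 4,
$$\frac1N\log\big(2^N\mathbb P(\mathcal E_0)\big)\ge s(\mathcal P(\gamma)-x')+K\lambda-o(1).\tag{11}$$

Gaussian integration by parts gives
$$E=s+\sum_uw_u(1-u^p)\ge\int\gamma\ge s.$$
The Gaussian tail of $H(\mathbf 1)$ gives $\mathbb P(\mathcal E_0)\le e^{-NE^2/2+o(N)}$. Since $\mathcal P(\gamma)\ge f$ and $s(x'-x)\le mx'/2$, (11) implies
$$E^2/2+K\lambda\le\log2+E|t|+\tfrac m2(E+\lambda)+o(1).$$
Thus $E$, $K\lambda$, $x'$, $s$ and $\int\gamma$ are bounded by a constant $C_0$, uniformly in small $t$.

*Step 3: producing peaks.* If $T=0$, then $\lambda\to0$, and Lemma 3 applies to $\mathcal E_0$ at height $Nx'$. If $T>0$, intersect $\mathcal E_0$ with the events
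$$\{TG_{\mathbf 1}\ge N\lambda\}\quad\text{and}\quad\{Y(\Sigma_u)\le\ell_u+N^{2/3}\text{ for all }u\in U\}.$$
Given $J$, these are independent and have probabilities at least $\frac12e^{-NK\lambda}$ and $\frac12$. Lemma 3 applies to the intersection. In both cases, with $t'=x'-f\ge t$, (11) gives
$$S_N(t')\ge s\big(\mathcal P(\gamma)-f-t'\big)-o(1).\tag{12}$$

*Step 4: the slope.* Fix $\delta\in(0,m/2)$, take $\kappa$ from Lemma 1(iii), and let $|t|\le\kappa/4$.

If $|s-m|<\delta$, then $t'=t$, and (12) gives $S_N(t)\ge-mt-\delta|t|-o(1)$.

Otherwise (12) gives $S_N(t')\ge s(\kappa-t')-o(1)$. If $t'>\kappa/2$ along a subsequence, then $s=m/2$ there. Since $t'$ is bounded and $S_N$ is monotone, this contradicts (10). Hence eventually $t'\le\kappa/2$, and
$$S_N(t)\ge S_N(t')\ge m\kappa/4-o(1)\ge-mt-o(1).$$

So $S(t)\ge-mt-\delta|t|$ for $|t|\le\kappa/4$. This proves (9). ∎

## 5. The effect of conditioning at scale one

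We now show that the potential $V$ in Lemma 2 is negligible even at scale one.

**Proposition 6.** *For fixed $x,y\in\mathbb R$,*
$$\mathbb E\big[(Y(\mathrm{Out})-a_N-y)_+\mid\mathcal C(a_N+x,0)\big]\le\mathbb E(L-a_N-y)_++o(1).$$

*Proof.* Put $\lambda=m/8$. We first show that, for all $z\in\mathbb R$ and $u\in[0,1]$,
$$\mathbb P\big(Y(\{|M|\ge u\})\ge a_N+z\big)\le Ce^{-\lambda z-cNu^2}.\tag{13}$$

Let $A=\{Y\ge a_N+z\}$ and let $H'$ be an independent copy of $H$. For nonempty $A$, put $W(A)=\mathbb E_{H'}\max_AH'$. For $\varepsilon\in[0,1]$, the field $Y+\varepsilon H'$ has the law of $Y+(\sqrt{1+\varepsilon^2}-1)H$. The maximum of the latter is at most $L+\frac{\varepsilon^2}2\max|H|$.

By (8), $\mathbb Ee^{2\lambda(L-a_N)}\le2$. Jensen's inequality, Cauchy–Schwarz and Gaussian concentration therefore give
$$\mathbb E\big[e^{\lambda(z+\varepsilon W(A))};A\ne\emptyset\big]\le\mathbb Ee^{\lambda(\max(Y+\varepsilon H')-a_N)}\le2e^{C\varepsilon^2N}.$$
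In particular, $\mathbb P(A\ne\emptyset)\le2e^{-\lambda z}$. For fixed $\delta\in(0,1)$, taking $\varepsilon$ to be a small multiple of $\delta u$ gives
$$\mathbb P\big(A\ne\emptyset,\ W(A)\ge\delta Nu\big)\le2e^{-\lambda z-c(\delta)Nu^2}.\tag{14}$$

By sign symmetry, we may replace $\mathbf 1$ in (13) by an independent uniform $\sigma\in\{\pm1\}^N$. The process $Z_\rho=|\sigma\cdot\rho|$ has constant mean at most $\sqrt N$. Also, $|Z_\rho-Z_{\rho'}|\le|\sigma\cdot(\rho\pm\rho')|$ for both signs. Hence
$$\|Z_\rho-Z_{\rho'}\|_{\psi_2}\le C\sqrt{N(1-|R(\rho,\rho')|)}\le C\|H'(\rho)-H'(\rho')\|_2 .$$
By (G3), $\mathbb E_\sigma\max_AZ\le CW(A)+\sqrt N$. Choose $\delta$ small. On $\{W(A)<\delta Nu\}$, the bounded-differences inequality gives $\mathbb P_\sigma(\max_AZ\ge Nu)\le Ce^{-cNu^2}$. Together with (14) and the bound on $\mathbb P(A\ne\emptyset)$, this proves (13).

By Lemma 2 and Proposition 5, it remains to bound $\mathbb E(\max_\Sigma(Y+V)-a_N-y)_+$. Fix $\eta>0$ with $2\lambda\eta\le c/2$, where $c$ is from (13). Split $\Sigma$ into three regions.

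- On $|M|\le N^{-2/5}$ we have $V\le2N^{-1/5}$. This region contributes at most $\mathbb E(L-a_N-y)_++o(1)$.
- For $N^{-2/5}<|u|<\eta$, (13) gives
$$\mathbb P\big(Y(\Sigma_u)+2N|u|^3\ge a_N+z\big)\le Ce^{-\lambda z-cN^{1/5}/2}.$$
Summing over $u$ and integrating over $z\ge y$ gives $o(1)$.
- The region $|M|\ge\eta$ contributes $o(1)$, by (2) with a sufficiently small exponent and $a_N=Nf+o(N)$. ∎

## 6. Proof of part (a)

Take any subsequence along which $L-a_N$ converges in law on $[-\infty,\infty)$. Such subsequences exist by (8). Call the limiting distribution function $D$. Refine the subsequence so that, for each rational $x$, the law of $Y(\mathrm{Out})-a_N$ given $\mathcal C(a_N+x,0)$ also converges. Call its limiting distribution function $\omega_x$. By Proposition 6 and (8), $\omega_x(y)\to1$ as $y\to\infty$, uniformly in $x$.

We claim that $\omega_x$ does not depend on $x$. By (G1), the function
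$$(x,y)\mapsto|\Sigma|\,\mathbb P\big(\mathcal C(a_N+x,0),\ Y(\mathrm{Out})\le a_N+y\big)$$
is log-concave. Take rational $x,x'$, real $y<y'$, and rational $\vartheta\in(0,1)$. Define $(x'',y'')$ by $(x',y')=(1-\vartheta)(x,y)+\vartheta(x'',y'')$. Since $\Lambda(a_N+x)\to e^{-mx}$, the factors $\Lambda$ cancel in the limit, leaving
$$\omega_{x'}(y')\ge\omega_x(y-)^{1-\vartheta}\,\omega_{x''}(y''-)^{\vartheta}.$$
As $\vartheta\downarrow0$ we have $y''\to\infty$, so $\omega_{x'}(y')\ge\omega_x(y-)$. Right-continuity and symmetry give $\omega_x=\omega_{x'}=:\omega$.

It follows that the measures
$$|\Sigma|\,\mathbb P\big(\mathbf 1\text{ is a peak},\ Y(\mathbf 1)-a_N\in dz,\ Y(\mathrm{Out})-a_N\in dy\big)$$
converge weakly to $me^{-mz}dz\,\omega(dy)$ on each set $\{z\ge x\}$. The diagonal is null for this limit. Hence (3) gives
$$1-D(x)=\int_x^\infty me^{-mz}\omega(z)\,dz.\tag{15}$$
Proposition 6, Fatou's lemma and (8) give
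$$\int_y^\infty(1-\omega(z))\,dz\le\int_y^\infty(1-D(z))\,dz\qquad(y\in\mathbb R).\tag{16}$$

The right side of (15) is at most $1$ for all $x$, so $\omega(-\infty)=0$. Divide (16) by $|y|$ and let $y\to-\infty$. This gives $D(-\infty)=0$. Thus $L-a_N$ is tight.

By (G1), $x\mapsto\mathbb P(L\le x)$ is log-concave. By tightness, there is $x_0$ such that this function is at most $1/4$ at $a_N-x_0$ and at least $1/2$ at $a_N+x_0$. Therefore $\mathbb P(L\le a_N-x)\le Ce^{-cx}$ for $x\ge0$. With (8), this gives $\sup_N\mathbb Ee^{c|L-\mathbb EL|}<\infty$ for some $c>0$. By (1) and Jensen's inequality, the same bound holds for $F_N$.

Finally, (15) shows that $1-D(x)\sim e^{-mx}$ as $x\to\infty$. If $\operatorname{Var}F_N\to0$ along a subsequence, then by (1) some such $D$ is the law of $TG$ plus a constant. This is impossible when $mT<1$. ∎

## 7. Proof of part (b)

Let $A=\{Y\ge a_N-N^{2/3}\}$.

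**Lemma 7 (overlap gap).** *For each $\eta>0$, with probability tending to one, all $\sigma,\rho\in A$ satisfy $|R(\sigma,\rho)|\le\eta$ or $R(\sigma,\rho)\ge r$.*

*Proof.* The event $\mathcal C=\mathcal C(a_N-N^{2/3},2N^{2/3})$ contains $\mathcal C(a_N,0)$, so $|\Sigma|\mathbb P(\mathcal C)\ge1$. Given $\mathcal C$, with probability tending to one we have $Y(\mathrm{Out})\le Nf+o(N)$, by (4), and $|H(\mathbf 1)|\le2N$, by the Gaussian tail bound. Lemma 3 at height $a_N$ then gives $|\Sigma|\mathbb P(\mathcal C)\le e^{o(N)}$.

By (8), $L\le a_N+N^{2/3}$ with probability tending to one. On this event, $\mathbf 1\in A$ implies $\mathcal C$. Given $\mathcal C$, (4) shows that $A$ meets $\mathrm{Out}\cap\{|M|\ge\eta\}$ with probability at most $e^{-c(\eta)N}$. A union bound over $\sigma$ finishes the proof. ∎

Now let $p\ge4$, so that $r=0.55$. Choose $\eta_N\to0$ slowly enough that Lemma 7 still holds with $\eta=\eta_N$. If $R(\sigma,\rho)\ge r$ and $R(\rho,\rho')\ge r$, then $R(\sigma,\rho')\ge2r-1>\eta_N$. So, on the event of the lemma, $R\ge r$ is an equivalence relation on $A$. This is the only use of $p\ge4$. Let $A_1,\dots,A_n$ be the classes, and put $n=0$ off that event.

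**Lemma 8.** *Every subsequential limit $D$ satisfies $D(x)\ge D_0(x):=\exp(-e^{-mx})$.*

*Proof.* Fix $x$ and $\tau>0$. With $H'$ an independent copy of $H$, put
$$\zeta=\sqrt{\tau/N}\,H',\qquad Y'(\sigma)=\sqrt{1-\tau/N}\,H(\sigma)+\zeta(\sigma)+TG_\sigma,\qquad L_i=\max_{A_i}Y'.$$
Then $Y'$ has the law of $Y$. Also, $\max|Y'-Y|\le N^{3/5}$ except with probability $e^{-c(\tau)N^{6/5}}$.

When this bound holds, every point with $Y'\ge a_N-N^{3/5}$ lies in $A$. If moreover $L_i\ge a_N-N^{3/5}$, then the maximizer of $Y'$ on $A_i$ is a peak of $Y'$. Hence, uniformly in $z\ge-N^{3/5}$,
$$\mathbb E\,\#\{i:L_i\ge a_N+z\}\le\Lambda(a_N+z)+o(1).\tag{17}$$

Let $\mathbb P'$ denote probability given $(J,(G_\sigma))$. Let $g$ be an independent standard normal variable, and put
$$\varepsilon^2=\tau\eta_N^p,\qquad p_i=\mathbb P'(L_i+\varepsilon g>a_N+x).$$
The field $\zeta+\varepsilon g$ has nonnegative covariances between different classes. Slepian's inequality gives
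$$\mathbb P'\big(\max_iL_i+\varepsilon g\le a_N+x\big)\ge\prod_i(1-p_i)\ge e^{-\sum_ip_i}-\max_ip_i.\tag{18}$$
For the last step, telescoping bounds $e^{-\sum p_i}-\prod(1-p_i)$ by $\frac e2e^{-\sum p_i}\sum p_i^2\le\max p_i$.

By (17) and Proposition 5,
$$\mathbb E\sum_ip_i\le\mathbb E\big[\Lambda(a_N+x-\varepsilon g);\,|g|\le N^{3/5}\big]+o(1)=e^{-mx}+o(1).$$

Next we bound $\max_ip_i$. Fix $\sigma\in A_i$ and write $\zeta(\rho)=R(\rho,\sigma)^p\zeta(\sigma)+\tilde\zeta(\rho)$, where $\tilde\zeta$ is independent of $\zeta(\sigma)\sim\mathcal N(0,\tau)$. Given $\tilde\zeta$, the variable $L_i$ increases in $\zeta(\sigma)$ with slope at least $r^p$. So its density under $\mathbb P'$ is at most $r^{-p}\tau^{-1/2}$. For $y>\max(x,0)$, it follows that
$$\max_ip_i\le\mathbb P(\varepsilon g>1)+\mathbb P'(\max Y'>a_N+y)+\frac{y-x+1}{r^p\sqrt\tau}.$$

With probability tending to one, $Y'\le a_N+x$ outside $A$. Also, $D$ is continuous by (15). Taking expectations in (18), and using Jensen's inequality and (8), we get
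$$D(x)\ge\exp(-e^{-mx})-e^{-my/2}-\frac{y-x+1}{r^p\sqrt\tau}.$$
Let $\tau\to\infty$, and then $y\to\infty$. ∎

To finish, put $\psi=D-D_0\ge0$. Both $1-D(z)$ and $1-D_0(z)$ are asymptotic to $e^{-mz}$, so $e^{mz}\psi(z)\to0$ as $z\to\infty$. By (15), $\omega=e^{mz}D'/m$ almost everywhere, while $D_0=e^{mz}D_0'/m$. Thus $\omega-D=e^{mz}\psi'/m-\psi$. By (16) and integration by parts,
$$0\le\int_y^\infty(\omega-D)\,dz=-\frac{e^{my}\psi(y)}m-\int_y^\infty(1+e^{mz})\,\psi(z)\,dz .$$
Hence $\psi\equiv0$, and $L-a_N$ converges in law to $G/m$.

Let $X$ be as in the theorem, independent of $G$. Then $X+TG$ has the law of $G/m$. This is immediate for $T=0$, and for $T>0$,
$$\mathbb P(T\log Z+TG\le x)=\mathbb E\exp(-e^{-x/T}Z)=\exp(-e^{-mx}).$$
The characteristic function of $G$ never vanishes. So (1) shows that $F_N-a_N-T\log(2^N/|\Sigma|)$ converges in law to $X$. Part (a) gives convergence of all moments and allows centring by the mean. Finally,
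$$\operatorname{Var}X=\operatorname{Var}(G/m)-\operatorname{Var}(TG)=\frac{\pi^2}6\Big(\frac1{m^2}-T^2\Big).\qquad∎$$
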